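# Learning DNF in Time $2^{\widetilde O(n^{2/9})}$ via Formulas of Low-Communication Leaf Gates

Claude

*Autonomous unpublished manuscript*

## Abstract

Evaluating a conjunction amounts to testing whether two sets are disjoint: the literals falsified by the example, and the literals of the term. We show that on any finite sample this test can be rewritten, up to a small error, as a small formula whose leaves are cheap communication protocols. The example's side of these protocols can be computed from the sample alone. Approximating the formula by a polynomial gives the following results.

- Polynomial-size DNF formulas on $n$ variables can be PAC-learned under every distribution in time $2^{\widetilde O(n^{2/9})}$. The previous bound, $2^{\widetilde O(n^{1/3})}$, is due to Klivans and Servedio (2001). The algorithm also learns polynomial-weight thresholds of conjunctions.
- Conjunctions can be agnostically learned under every distribution in time $2^{\widetilde O(n^{2/9})}$, even with inverse-polynomial excess error. The previous bound was $2^{\widetilde O(n^{1/3})}$.

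## 1 Introduction

A DNF formula is an OR of conjunctions of literals, called terms. Whether small DNF formulas can be learned efficiently from random examples, under an arbitrary distribution, has been a central question in learning theory since Valiant [Val84] introduced the PAC model. Three lines of work are relevant here.

- **Learning DNF.** Bshouty [Bsh96] and Tarui and Tsukiji [TT99] learned polynomial-size DNF in time $2^{\widetilde O(\sqrt n)}$. Klivans and Servedio [KS04] lowered the exponent to $n^{1/3}$, which is still cited as the best known bound in [CFPS26]. Their algorithm learns a halfspace over a fixed set of features. Razborov and Sherstov [RS10] proved that every such set must have size $2^{\Omega(n^{1/3})}$.
- **Agnostic learning of conjunctions.** Polynomial regression [KKMS08] takes time $2^{\widetilde O(\sqrt n)}$. Diakonikolas, Kane, and Ren [DKR25] reduced this to $2^{\widetilde O(n^{1/3})}$ by adapting to the distribution (see also [CPS26]).
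- **Disjointness under product distributions.** Its classical communication complexity is $\Theta(\sqrt n)$ for constant error [BFS86, BGK15, HMST26]. Bottesch, Gavinsky, and Klauck [BGK15] give the bound $\widetilde\Theta(n^{1/4})$ for quantum protocols. Their upper bound depends polynomially on the inverse error and uses the distributions of both inputs. A DNF learner needs inverse-polynomial error, and it has no distribution over terms to work with.

We improve the first two bounds by bringing in the approach of Kabanets, Koroth, Lu, Myrisiotis, and Oliveira [KKLMO20] to formulas with low-communication leaves.

### 1.1 Results

An $s$-term DNF is a special case of a *weight-$s$ threshold of conjunctions*. This is a function $\mathbf 1[\sum_j a_jT_j(x)\ge b]$, where the $T_j$ are conjunctions, the $a_j$ and $b$ are integers, and $\sum_j|a_j|\le s$.

**Theorem 1 (Learning DNF).** *Weight-$s$ thresholds of conjunctions over $\{0,1\}^n$, and in particular $s$-term DNF formulas, can be PAC-learned under every distribution, to accuracy $\varepsilon$ and with failure probability $\beta$, in time*
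$$\exp\!\big(n^{2/9}\cdot\operatorname{polylog}(ns)\big)\cdot\operatorname{poly}(1/\varepsilon,\log(1/\beta)).$$

**Theorem 2 (Agnostic learning).** *Conjunctions over $\{0,1\}^n$ can be agnostically learned under every distribution, to error $\mathrm{opt}+\varepsilon$ and with failure probability $\beta$, in time $\exp(n^{2/9}\cdot\operatorname{polylog}(n/\varepsilon))\cdot\operatorname{poly}(\log(1/\beta))$.*

Both results follow from a structural theorem. For $x,t\subseteq[n]$, let $f_t(x)=1$ if $x\cap t=\emptyset$, and $f_t(x)=0$ otherwise.

**Theorem 3 (Features from the sample).** *There is an algorithm that takes $\delta\in(0,1/2)$ and a multiset $X$ of at most $2^n$ subsets of $[n]$. It outputs $r\le\exp(n^{2/9}\operatorname{polylog}(n/\delta))$ functions $X\to\{0,1\}$, including the constant $1$, with the following property. For every $t\subseteq[n]$, some $q$ in their linear span satisfies*
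$$\mathbf E_{x\sim X}\,|q(x)-f_t(x)|\le\delta .$$
*The running time is $\operatorname{poly}(|X|)\cdot\exp(n^{2/9}\operatorname{polylog}(n/\delta))$.*

The features depend on $X$, so the lower bound of [RS10] does not apply. The approximator $q$ can be very large on a few points, so the quantum lower bound of [BGK15] does not apply either.

### 1.2 Techniques

We start from the main idea of [KKLMO20], which builds on Tal [Tal17].

**(A)** Suppose that the leaves of a size-$m$ formula have cheap two-party protocols. Replace the formula by an approximating polynomial of degree about $\sqrt m$. Each monomial then has a protocol of cost about $\sqrt m$, so the function is close to a linear combination of rectangles.

In [KKLMO20] the formula and the protocols are given. We construct them from the data. Alice holds an example $x\in X$, Bob holds the term $t$, and Alice's strategy depends only on $X$. The learner can therefore list her sides of all the rectangles without knowing $t$.

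**(B)** Up to error $\delta$, disjointness is an AND of $\widetilde O(\sqrt n)$ protocols of polylogarithmic cost.

To prove (B), the players repeatedly cut their sets into *pieces* that lie in small public *containers*. The analysis adapts the sifting and positivity arguments of Kelley and Meka [KM23], in the matrix form of [KLM24, AFKLM24]. In our version Bob's containers are also computed from $X$, with no distribution over $t$.

Together, (A) and (B) give the exponent $1/4$. To go further, we treat pieces according to the sizes of their containers.

- Pieces with large containers are few. The players announce them, which shrinks the universe.
- Pieces with medium containers are announced in groups, and (B) is applied to each group.
- For pieces with small containers we use truncated inclusion–exclusion. This converges quickly unless a few intersections predict many others. We therefore expand only over unpredicted intersections, in the spirit of Whitney's broken-circuit theorem [Whi32], and handle the predicted ones by (A). A covering procedure, related to the spreadness arguments of [ALWZ21], keeps the predicted part small.

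### 1.3 Concluding remarks

Our learners are improper, and we do not obtain an online mistake bound. We have not optimized the logarithmic factors, whose exponents are large constants. The exponent $2/9$ comes from balancing the medium and small cases, and we have no reason to think it is optimal. It remains open whether DNF can be learned in time $2^{n^{o(1)}}$.

### 1.4 Organization

Section 3 proves (B) and handles large and medium pieces. Section 4 handles small pieces and proves Theorem 3. Section 5 derives Theorems 1 and 2. The decomposition lemma used in Section 3 is proved in Appendix A.

## 2 Preliminaries

### 2.1 Notation

We identify sets with their indicator vectors, and $\|\cdot\|$ is the Euclidean norm. Put $\ell=\lceil\log_2 n\rceil+3$. In Sections 2–4 and Appendix A, $\widetilde O(\cdot)$ hides factors polynomial in $\log(n/\delta)$, and probabilities are over a uniform $x\in X$ unless stated otherwise. It suffices to prove Theorem 3 with error $O(\delta)$.

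### 2.2 Communication complexity

Both players know $X$. Alice's behavior in every protocol is fixed in advance and depends only on $X$ and her input. Bob is unrestricted, and he may invoke a subprotocol by sending its name.

For a partial transcript $h$, the *population* $X_h$ consists of the $x\in X$ for which Alice would send her messages in $h$. If $h$ occurs for Bob's input $t$, then $X_h$ is exactly the set of inputs leading to $h$. We call an object *public* if it is computed from $X$ and the transcript. In particular, the conditional probability given $h$ of any property of $x$ is public.

**Definition 4 (Cost).** Fix $t$. A function $q\colon X\to\mathbb R$ has *cost* $c$ if it is a linear combination of Boolean functions, each of which Bob can evaluate by exchanging at most $c$ bits with Alice. A *gate* is a Boolean function that he can evaluate with $\widetilde O(1)$ bits, given the transcript so far.

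Costs add under products and do not increase under linear combinations. If a protocol of length $c$ is run first, and $q$ has cost $c'$ on each resulting population, then $q$ has cost $c+c'$. A function of cost $c$ lies in the span of the indicators of the populations $X_h$ with $|h|\le c$. **These indicators do not depend on $t$.**

### 2.3 Approximating polynomials

Let $m\ge1$ and $\gamma\in(0,1/2)$. By [BCWZ99], there is a multilinear polynomial of degree $D=O(\sqrt{m\log(1/\gamma)})$ that maps $\{0,1\}^m$ into $[0,1]$ and is pointwise within $\gamma$ of $\mathsf{AND}_m$. By Möbius inversion, its coefficients have total absolute value at most $(2m+1)^D$. Substituting gates for the variables gives the form of (A) that we need.

**Lemma 5.** *An AND of $m\le 2^{\widetilde O(1)}$ gates has a pointwise $\gamma$-approximator with values in $[0,1]$ and cost $\widetilde O(\sqrt{m\log(1/\gamma)})$.*

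### 2.4 Pseudorandomness

**Lemma 6.** *Let $N$ be a sum of $k$-wise independent indicators, with $\mathbf E N\le a$. Then $\Pr[N\ge\max(k,6a)]\le2^{-k}$.*

*Proof.* For an integer $y\ge\max(k,6a)$, we have $\Pr[N\ge y]\le\mathbf E\binom Nk/\binom yk\le(ea/k)^k/(y/k)^k\le2^{-k}$. ∎

## 3 Formulas of low-communication gates for disjointness

We need the following lemma, whose proof is in Appendix A.

**Lemma 7 (Decomposition).** *Let $U\subseteq[n]$ with $|U|\le4^h\le4n$. Let $Y$ be a multiset of at most $2^n$ subsets of $U$, and let $\eta\ge(\delta/n)^{O(1)}$. In time $\operatorname{poly}(|Y|)2^{\widetilde O(1)}$ one can compute $2^{\widetilde O(1)}$ rules. Rule $a$ has a set $V_a\subseteq U$, an integer $g_a$ with $|V_a|\le4^{g_a}$, and a family $\mathcal B_a$ of $2^{\widetilde O(1)}$ pairs $(B,h')$ with $B\subseteq V_a$ and $|B|\le4^{h'}$. The following hold.*

1. *The algorithm partitions each $y\in Y$ into pieces $y_a\subseteq V_a$, at most one per rule, with $\sum_a2^{g_a}\le8\ell^22^h$ over the rules used by $y$. Let $Y_a$ be the multiset of all pieces produced by rule $a$.*
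2. *Suppose that $t\subseteq V_a$ is disjoint from at least an $\eta$ fraction of $Y_a$. Then $t$ can be partitioned into pieces, each contained in $B$ for some $(B,h')\in\mathcal B_a$, with $\sum2^{h'}\le2^{g_a}/(16\ell^2)$ over these pieces.*

We call $V_a$ or $B$ the *container* of a piece, and $2^{g_a}$ or $2^{h'}$ its *weight*. A piece of weight $w$ has a container of size at most $w^2$. The index of the rule, together with that of the pair $(B,h')$ in item 2, is the *name* of the piece.

### 3.1 An AND of $\widetilde O(\sqrt n)$ gates

**Theorem 8.** *Let $U,h,Y$ be as in Lemma 7 and public, and let $\delta'\ge(\delta/n)^{O(1)}$. Suppose that Alice holds $y\in Y$ and Bob holds $t\subseteq U$. There are $N(h)=8\ell^22^h$ gates whose AND equals $f_t(y)$ for all but a $\delta'$ fraction of $y\in Y$.*

*Proof.* Use Lemma 7 with $\eta=\delta'/N(h)$, and keep this $\eta$ throughout the recursion. Gate number $u\in[N(h)]$ works as follows.

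1. Alice gives her pieces disjoint intervals of $[N(h)]$, with $2^{g_a}$ positions for $y_a$. If $u$ is unassigned, the output is $1$. Otherwise she sends the rule $a$ whose interval contains $u$, and the position $u'$ of $u$ in that interval.
2. If $t\cap V_a$ is disjoint from less than an $\eta$ fraction of $Y_a$, Bob *rejects* and the output is $0$. Otherwise he partitions $t\cap V_a$. He gives a piece of weight $2^{h'}$ an interval of $N(h')$ positions in $[2^{g_a}]$, which is possible by item 2 of Lemma 7. If $u'$ is unassigned, the output is $1$. Otherwise he sends the corresponding pair $(B,h')$ and the position $u''$ of $u'$ in its interval.
3. They continue with gate $u''$ for the instance $(B,h',\{y'\cap B:y'\in Y_a\})$. Alice's input is $y_a\cap B$ and Bob's input is his piece.

Since $2^{h'}\le2^{g_a}/(16\ell^2)\le2^{h-1}$, there are at most $\ell$ rounds. Each round uses $\widetilde O(1)$ bits.

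Suppose that $i\in y\cap t$. Then $i$ lies in some piece $y_a$. Either Bob rejects at $a$, or $i$ lies in one of his pieces. By induction, some gate outputs $0$.

We show by induction that at most $\eta N(h)|Y|$ members of $Y$ are disjoint from $t$ and make some gate output $0$. If Bob rejects at rule $a$, that rule accounts for at most $\eta|Y_a|$ of them. Otherwise it accounts for at most $\sum\eta N(h')|Y_a|$, summed over his pieces. Both quantities are at most $\eta2^{g_a}|Y_a|$. Finally, $\sum_a2^{g_a}|Y_a|\le N(h)|Y|$ by item 1 of Lemma 7. ∎

### 3.2 Large pieces

**Lemma 9.** *There is a protocol of length $\widetilde O(n^{2/9})$ that either rejects or leaves each player with a list of pieces of his or her input, such that:*

1. *Each piece has a name of $\widetilde O(1)$ bits. The name and the transcript determine its container and its weight. Each weight is at most $n^{5/18}$, and the total weight is $\widetilde O(\sqrt n)$.*
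2. *If $x\cap t\neq\emptyset$ and the protocol does not reject, then some listed piece meets the other player's input.*
3. *The probability that $x\cap t=\emptyset$ and the protocol rejects is at most $\delta$.*

*Proof.* The players maintain a public set $U$ with $|U|\le4^h$, starting from $U=[n]$ and $h=\lceil\log_4n\rceil$. In each round they apply Lemma 7 to the sets $x'\cap U$, where $x'$ ranges over the current population. Call a piece *large* if its weight exceeds $n^{5/18}$.

Alice announces the names of her large pieces and lists her other pieces. For each announced rule $a$, Bob either rejects, as in Theorem 8, or partitions $t\cap V_a$. He announces the names of his large pieces and lists the others. The new $U$ is the union of the containers of his large pieces.

Bob's pieces in this round have total weight at most $2^{h-1}$. Hence the new $U$ has size at most $4^{h-1}$, and $U$ becomes empty within $\ell$ rounds. Each round has $\widetilde O(\sqrt n/n^{5/18})=\widetilde O(n^{2/9})$ large pieces. An element of $x\cap t\cap U$ either enters a listed piece or stays in $U$, which proves item 2. In one round, the probability of a wrong rejection is at most $\eta N(h)$. A suitable $\eta$ gives item 3. ∎

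We call a listed piece *small* if its weight is at most $n^{1/6}$, and *medium* otherwise.

### 3.3 Medium pieces

**Lemma 10.** *After the protocol of Lemma 9, there is a Boolean function $F_{\rm med}$ that, except with probability $\delta$, indicates whether every medium piece avoids the other player's input. It has a pointwise $\delta$-approximator with values in $[0,1]$ and cost $\widetilde O(n^{2/9})$.*

*Proof.* Fix an owner and a weight $w\in(n^{1/6},n^{5/18}]$. There are at most $2\ell$ such choices. The owner divides the pieces of weight $w$ into groups of at most $b=\lceil wn^{-1/18}\rceil$ pieces. After padding with empty groups, there are $m=\widetilde O(n^{5/9}/w^2)$ groups.

To test one group, the owner announces its names. The union of its containers is then a public set of size at most $bw^2$. Apply Theorem 8 on this set, to the union of the group's pieces and the other player's input, with error $\delta/(2\ell m)$. This defines a Boolean function for the group. By Lemma 5, that function has a $[0,1]$-valued approximator with pointwise error $\gamma=\delta/(8\ell m)$ and cost $\widetilde O(b+(bw^2)^{1/4})$.

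Substitute these approximators into a multilinear $\gamma$-approximator of $\mathsf{AND}_m$. At a point of $[0,1]^m$, a multilinear polynomial equals its expectation on independent bits with those means. So the result lies in $[0,1]$ and has pointwise error at most $(m+1)\gamma$. Its cost is
$$\widetilde O\big(\sqrt m\,(b+(bw^2)^{1/4})\big)=\widetilde O\big(n^{2/9}+n^{19/72}w^{-1/4}\big)=\widetilde O(n^{2/9}).$$
Take the product over all owners and weights. ∎

## 4 Small pieces

Throughout this section,
$$\theta=n^{-2/9},\qquad\kappa=\lceil n^{1/18}\rceil .$$
We also use parameters $R,A=\widetilde O(1)$, chosen in Lemma 11, and integers $d\le\lambda=\widetilde O(n^{5/36})$ with $2^\lambda\ge\kappa$, chosen in Lemma 13. The choice of $R$ and $A$ does not depend on $d$ or $\lambda$.

### 4.1 The protocol

The protocol follows that of Lemma 9. It processes four lists in order:

1. Alice's small pieces.
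2. Bob's small pieces.
3. Alice's *leftovers*.
4. Bob's leftovers.

Leftovers are single elements of small pieces, set aside while the first two lists are processed. A leftover has weight $1$ and is its own container. There will be $\widetilde O(\sqrt n)$ of them.

**Slots.** Each list has a fixed set of slots, and each slot $u$ has a weight $w_u$. For each power of two $w\le n^{1/6}$, we provide $\widetilde O(\sqrt n/w)$ slots of weight $w$. The owner puts the pieces into distinct slots of matching weight. Let $W=\widetilde O(\sqrt n)$ be the total weight of all slots.

**Events.** Each list has $2^{\widetilde O(1)}$ *events*. An event $e$ has a weight $w_e$, a set $V_e$, and an indicator $\varphi_e(x)$ that Alice can compute.

- For Alice's lists, an event is a pair consisting of a slot and a possible name of that weight. The set $V_e$ is the container, and $\varphi_e(x)=1$ if the slot holds a piece with that name.
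- For Bob's lists, an event is any possible name, whether or not it is on his list. The set $V_e$ starts as the container and may shrink. We put $\varphi_e(x)=\mathbf 1[x\cap V_e\neq\emptyset]$. If $e$ is on his list, its slot is the one where he put it.

For an event that names a piece on the owner's list, let $g_e(x)$ indicate whether the whole piece avoids the other player's input. For leftovers, $g_e$ is a gate. For the first two lists, we replace $g_e$ by the AND of $\widetilde O(w_e)$ gates given by Theorem 8 on the container, with error $\delta/W$. Here the population is the one at the end of Lemma 9, restricted to $\varphi_e=1$ for Alice's list. Except with probability $\delta$, all these functions are correct on the pieces that the players hold. For Alice's lists, set $g_e=1$ when $\varphi_e=0$.

**Phases.** Each list is processed in $A$ phases, and we number all phases consecutively by $j=1,\dots,4A$. Initially all events of the list are *live*. If after its $A$ phases some live event has $\varphi_e(x)=1$, Alice aborts. Each phase has three steps.

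**Step 1 (Size).** Alice announces the least power of two $Y$ with $Y\ge\sum_{e\text{ live}}w_e\varphi_e(x)$. If this sum is zero, she announces $Y=0$, all events cease to be live, and the phase is empty.

**Step 2 (Trimming).** A *test* is one of the exchanges of $\widetilde O(1)$ bits described below. It *succeeds* if it exhibits an element of $x\cap t$. While some test succeeds with probability at least $\theta$ in the current population, Bob runs such a test. If it succeeds, the protocol halts. Bob aborts after $\lceil\theta^{-1}\ln(1/\delta)\rceil$ failed tests in the whole protocol.

*For Alice's lists*, a test is as follows. Bob names a slot, Alice names its piece, Bob names an element of $t$, and Alice says whether it lies in that piece. Once no test qualifies, define for each live $e$ of positive probability
$$V_e^*=\{i\in V_e:\Pr[i\text{ lies in the piece}\mid\varphi_e=1]\ge1/w_e\}.$$
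Call $e$ *active* if $t\cap V_e^*\ne\emptyset$. Since no test qualifies, the active events in a slot $u$ have total probability at most $\theta w_u$.

Consider the elements of Alice's live pieces that lie outside the corresponding sets $V_e^*$. A slot $u$ contributes at most $w_u^2/w_u=w_u$ of them in expectation. Alice says whether their number exceeds twice the total weight of this list's slots, which happens with probability at most $1/2$.

- If it does, Step 2 restarts. She aborts after $\lceil\log_2(4A/\delta)\rceil$ restarts in one phase.
- If it does not, these elements become leftovers. Her answer at most doubles every probability.

*For Bob's lists*, define for each live $e$ the public sets $V^0=V_e$ and
$$V^{r+1}=\{i\in V^r:\nu_r(i)<2\theta/w_e\},\qquad\nu_r(i)=\mathbf E\left[\frac{\mathbf 1[i\in x]}{|x\cap V^r|}\right],\qquad 0\le r<\ell,$$
where $0/0=0$. A test is as follows. Bob names $e$, $r$, and a number $k\in[n]$. If $x\cap V^r$ is nonempty, Alice sends its element of index $k\bmod|x\cap V^r|$. Bob says whether it lies in $t$. Averaging over $k$, some such test succeeds with probability at least $\nu_r(t\cap V^r)/2$.

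So once no test qualifies, $|t\cap(V^r\setminus V^{r+1})|<w_e$ for every $r$. The players then replace $V_e$ by $V^\ell$. The elements of Bob's piece that were removed become leftovers, and there are fewer than $\ell w_e$ of them. The *active* events are the live names on his list.

We bound the probability of the trimmed event. We have
$$\mathbf E\left[\frac{|x\cap V^{r+1}|}{|x\cap V^r|}\right]=\nu_r(V^{r+1})\le w_e^2\cdot\frac{2\theta}{w_e}=2\theta w_e.$$
If $x$ meets $V^\ell$, then one of these $\ell$ ratios exceeds $1/2$. Hence $\Pr[\varphi_e=1]\le4\ell\theta w_e$.

Pieces of weight $1$ produce no leftovers in either case. Let $Z_j$ be the population at the end of Step 2, and put $p_j(e)=\Pr_{Z_j}[\varphi_e=1]$. We have shown that for every slot $u$,
$$\sum_{e\text{ active in slot }u}p_j(e)\le4\ell\theta w_u.\tag{1}$$

**Step 3 (Covering).** For $x\in Z_j$, set $\chi_{j,e}(x)=\varphi_e(x)$ if $e$ is live, and $\chi_{j,e}(x)=0$ otherwise. The functions $\chi_{i,e}$ of earlier phases keep their final values.

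A *link* is a set $S$ of at most $d$ pairs $(i,e)$ with $i\le j$. Write $\chi_S=\prod_{(i,e)\in S}\chi_{i,e}$ and $Z_{j,S}=\{x\in Z_j:\chi_S(x)=1\}$. The events *predicted* by $S$, and the *load* of $x$, are
$$B_{j,S}=\Big\{e\text{ live}:\Pr_{Z_{j,S}}[\chi_{j,e}=1]>R\,p_j(e)\Big\},\qquad L_S(x)=\sum_{e\in B_{j,S}}w_e\chi_{j,e}(x).$$
If $Z_{j,S}$ is empty, so is $B_{j,S}$. Let $\bar L_S$ be the mean load over $Z_{j,S}$. We say that $x\in Z_{j,S}$ *qualifies* for $S$ if $L_S(x)\ge\max(Y/\kappa,\bar L_S/2)$.

The players run the following public procedure. While there is a link $S$ for which $Z_{j,S}$ is nonempty and at least a $2^{-\lambda}$ fraction of it qualifies:

- Record the current set $B_{j,S}$.
- Every qualifying $x$ *uses* this record, which sets $\chi_{j,e}(x)=0$ for all $e$ in it.
- Recompute all the quantities above.

From now on, the notation refers to the final values. Alice announces the records she used, and we let $\mathcal U^{\rm A}$ be their union. Thus $\chi_{j,e}(x)=1$ exactly when $e$ is live, $e\notin\mathcal U^{\rm A}$, and $\varphi_e(x)=1$.

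For Bob's lists there is one more operation. While some $B_{j,S}$ contains active events, not yet cut, of total weight more than $W/\kappa$, Bob announces $S$ and *cuts* all of $B_{j,S}$. His choices ignore Alice's announcement. Let $\mathcal U^{\rm B}$ be the union of the sets he cuts. For Alice's lists, $\mathcal U^{\rm B}=\emptyset$.

Let $\mathcal A_j$ be the set of active events outside $\mathcal U^{\rm B}$. For fixed $t$, it is determined by the transcript up to the end of Step 2. The live events of the next phase are those in $\mathcal U^{\rm A}\cup\mathcal U^{\rm B}$.

### 4.2 Analysis of the protocol

Each $x$ uses at most $\kappa$ records per phase, since each use removes weight at least $Y/\kappa$. The set $Z_{j,S}$ only shrinks during the procedure. While its size stays within a factor of two, $S$ therefore creates at most $2\kappa2^\lambda$ records. There are $2^{\widetilde O(d)}$ links, and so $2^{\widetilde O(\lambda)}$ records. Bob makes at most $\kappa$ cuts. The whole protocol thus has length
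$$\widetilde O(1/\theta+\kappa\lambda)=\widetilde O(n^{2/9}).$$

At the end of the procedure, $\bar L_S<2Y/\kappa$ for every $S$ with $Z_{j,S}\neq\emptyset$. Otherwise, since loads are at most $Y$, at least a $1/\kappa$ fraction of $Z_{j,S}$ would have load at least $\bar L_S/2$ and would qualify. It follows that fewer than a $2^{-\lambda}$ fraction have load at least $Y/\kappa$. For Alice's lists $Y\le2W$. We conclude:

> **(2)** For Alice's lists, $L_S(x)\le2W/\kappa$ for all but a $2^{-\lambda}$ fraction of $Z_{j,S}$. For Bob's lists, $\mathcal A_j\cap B_{j,S}$ has total weight at most $W/\kappa$.

**Lemma 11.** *For suitable $R,A=\widetilde O(1)$, the protocol aborts with probability $O(\delta)$.*

*Proof.* Each test fails with conditional probability at most $1-\theta$, and each restart has conditional probability at most $1/2$. So aborts in Step 2 have total probability $O(\delta)$. It remains to bound the probability that a live event with $\varphi_e=1$ survives $A$ phases of one list.

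Let $\psi(p)=p(2+\ln(1/p))$. Both $\psi(p)$ and $\psi(p)-p$ are nonnegative, increasing, and concave on $[0,1]$. For every $\Lambda\geq 1$, we also have $\psi(p)\le\Lambda p+\exp(1-\Lambda)$. Choose $\Lambda=\widetilde O(1)$ so that $\tau=\exp(1-\Lambda)\sum_ew_e$ is at most $\delta/(8\Lambda)$, and put $R=8\Lambda$.

At any point of the protocol, let $p(e)$ be the current probability that $\varphi_e=1$, and set
$$\Phi=\sum_{e\text{ live}}w_e\psi(p(e)),\qquad M=\sum_{e\text{ live}}w_ep(e).$$
Both are zero if the protocol has stopped. Let $\Phi_j$ and $M_j$ be their expectations at the start of phase $j$. Then $\mathbf E Y\le2M_j$ and $\Phi_j\le\Lambda M_j+\tau$. By concavity and monotonicity, Steps 1 and 2 do not increase $\mathbf E[\Phi-M]$.

Now condition on the transcript at the end of Step 2, and write $p=p_j$. For a set $B$ of events, let $M(B)=\sum_{e\in B}w_ep(e)$. At every stage of the covering procedure, the definition of prediction gives
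$$M(B_{j,S})\le\bar L_S/R.\tag{3}$$
Let $p'$ denote probabilities after the announcements of Step 3.

*Alice's events.* When $x$ uses a record, it removes weight at least $\bar L_S/2$. So by (3), every $x$ satisfies
$$M(\mathcal U^{\rm A})\le\frac2R\sum_{e\in\mathcal U^{\rm A}}w_e\varphi_e(x).$$
Fix an announcement and put $a=\sum_{e\in\mathcal U^{\rm A}}w_ep'(e)$. Averaging gives $M(\mathcal U^{\rm A})\le2a/R$. By the log-sum inequality,
$$\sum_{e\in\mathcal U^{\rm A}}w_ep'(e)\ln\frac{p'(e)}{p(e)}\ge a\ln(R/2)\ge a.$$
Therefore
$$\sum_{e\in\mathcal U^{\rm A}}w_e\psi(p'(e))\le\sum_{e\text{ live}}w_ep'(e)\big(1+\ln(1/p(e))\big),$$
where "live" refers to phase $j$. Since $\mathbf E p'(e)=p(e)$, the right side has expectation $\Phi-M$.

*Bob's events.* He cuts at most $\kappa$ sets. By (3), each has $M(B_{j,S})\le2Y/(\kappa R)$. The set $\mathcal U^{\rm B}$ does not depend on Alice's announcement. So by concavity its expected contribution is at most
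$$\sum_{e\in\mathcal U^{\rm B}}w_e\psi(p(e))\le2\Lambda Y/R+\tau.$$

Adding the two contributions and averaging,
$$\Phi_{j+1}\le\Phi_j-M_j+\frac{4\Lambda}{R}M_j+\tau\le\Big(1-\frac1{2\Lambda}\Big)\Phi_j+2\tau.$$
The initial potential is $2^{\widetilde O(1)}$. After $A=\widetilde O(1)$ phases its expectation is at most $\delta$. This bounds the expected number of live events with $\varphi_e=1$. ∎

Call a run *complete* if it does not reject, halt, or abort. On a complete run, define
$$y_{j,e}=\chi_{j,e}\,(1-g_e),\qquad F_{\rm small}=\prod_{j=1}^{4A}\prod_{e\in\mathcal A_j}(1-y_{j,e}).$$

**Lemma 12.** *Suppose that the run is complete and the functions $g_e$ are correct. Then $F_{\rm small}=1$ if and only if every small piece avoids the other player's input.*

*Proof.* If $y_{j,e}=1$, then a small piece, or a leftover taken from one, meets the other input.

Conversely, suppose that $i\in x\cap t$ lies in a small piece. If $i$ becomes a leftover, consider that leftover in place of the piece. Let $e$ be the corresponding event. Then $\varphi_e(x)=1$ for as long as $e$ is live. Since the run is complete, there is a phase $j$ in which $e$ is live but lies outside $\mathcal U^{\rm A}\cup\mathcal U^{\rm B}$. The element $i$ was not trimmed, so $e$ is active. Hence $e\in\mathcal A_j$ and $y_{j,e}=1$. ∎

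### 4.3 The approximating polynomial

**Lemma 13.** *For suitable $d\le\lambda=\widetilde O(n^{5/36})$, there is a function $q_{\rm small}$ of cost $\widetilde O(n^{2/9})$ with*
$$\mathbf E\big[\mathbf 1[\text{the run is complete}]\cdot|q_{\rm small}-F_{\rm small}|\big]=O(\delta).$$

*Proof.* We reduce to products over few slots, expand each product, and approximate the resulting terms.

**Reducing to few slots.** Let $G$ be the least power of two that is at least $n^{5/18}$. Hash all slots into $[G]$ with a $\lambda$-wise independent function, whose seed has $\widetilde O(\lambda)$ bits. We take $\lambda\ge C\log n$ for a large constant $C$. By Lemma 6, applied to each weight class with $k=\Theta(\log n)$, at least half of the seeds are *balanced*. This means that every bucket has total weight $\widetilde O(W/G+n^{1/6})=\widetilde O(n^{2/9})$.

For $J\subseteq[G]$, let $\mathcal A_j^J$ consist of the events of $\mathcal A_j$ whose slots hash into $J$. Let $F_J$ be the product defining $F_{\rm small}$, restricted to these events. Now $F_{\rm small}$ is the AND of the $G$ functions $F_{\{k\}}$. By Section 2.3, it is pointwise within $\delta$ of
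$$\sum_{|J|\le D}c_JF_J,\qquad\text{where }D=\widetilde O(n^{5/36})\text{ and }\sum_J|c_J|\le(2G+1)^D.\tag{4}$$
For a balanced seed and $|J|\le D$, inequality (1) gives
$$R\sum_{e\in\mathcal A_j^J}p_j(e)\le\mu,\qquad\text{where }\mu=\widetilde O(\theta Dn^{2/9})=\widetilde O(D).\tag{5}$$

**Expanding $F_J$.** A *state* consists of a phase $j$, a link $S$, a *pool* $\mathcal F\subseteq\mathcal A_j^J$, and a set $P$ of pairs from earlier phases. It represents the function
$$\prod_{(i,e)\in S}y_{i,e}\prod_{(i,e)\in P}(1-y_{i,e})\prod_{e\in\mathcal F}(1-y_{j,e})\prod_{i>j}\prod_{e\in\mathcal A_i^J}(1-y_{i,e}).$$
The initial state has $j=1$, $S=P=\emptyset$, and $\mathcal F=\mathcal A_1^J$. It represents $F_J$.

Given a state, list the unpredicted events $\mathcal F\setminus B_{j,S}$ in a fixed order as $e_1,\dots,e_m$. Apply the identity
$$\prod_{k=1}^m(1-y_{j,e_k})=1-\sum_{k=1}^my_{j,e_k}\prod_{k'>k}(1-y_{j,e_{k'}}).$$
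Each term on the right gives a new state.

- For the term $1$, move the remaining events $\mathcal F\cap B_{j,S}$ into $P$. Go to phase $j+1$ with pool $\mathcal A_{j+1}^J$.
- For the $k$-th summand, add $(j,e_k)$ to $S$, remove $e_1,\dots,e_k$ from the pool, and change the sign. Predicted events stay in the pool.

We *discard* a state as soon as $|S|=d$. We *keep* a state that has passed the last phase.

**The discarded states.** A discarded state is at most $\chi_S$ in absolute value. Consider a state in phase $j$, and put $z=R\sum_{e\in\mathcal F}p_j(e)$. Sum $\chi_{S'}$ over all the links $S'$ obtained from this state by exactly $r$ further additions in phase $j$. We claim that the expectation of this sum over $Z_{j,S}$ is at most $z^r/r!$.

This is clear for $r=0$. Each $e_k$ is unpredicted, so $\chi_{j,e_k}=1$ has probability at most $z_k=Rp_j(e_k)$ in $Z_{j,S}$. By induction, the expectation is at most
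$$\sum_kz_k\frac{(z-z_1-\dots-z_k)^{r-1}}{(r-1)!}\le\int_0^z\frac{(z-v)^{r-1}}{(r-1)!}\,dv=\frac{z^r}{r!}.$$

The states generated up to and during phase $j$ are determined by $t$, $J$, the seed, and the transcript up to the end of Step 2 of that phase. We may therefore apply the claim one phase at a time, starting from the last. Runs that stop early contribute zero. By (5), the expected total of the discarded states is at most
$$\sum_{r_1+\dots+r_{4A}=d}\ \prod_j\frac{\mu^{r_j}}{r_j!}=\frac{(4A\mu)^d}{d!}.$$
Choose $d=\widetilde O(D)$ so that this is at most $\delta(2G+1)^{-D}$.

**The kept states.** A kept state is determined by its sequence of additions to $S$. There are $2^{\widetilde O(d)}$ possible sequences. Up to sign, the state equals
$$\chi_S\sum_{S'\subseteq S}(-1)^{|S'|}\prod_{(i,e)\in S'}g_e\prod_{(i,e)\in P}(1-y_{i,e}).\tag{6}$$
Bob announces the seed, $J$, and the sequence, using $\widetilde O(\lambda)$ bits. Alice replies with $\chi_S$. Assume that $\chi_S=1$.

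Let $S_j$ be the part of $S$ from phases up to $j$. The events of $P$ from phase $j$ lie in $\mathcal A_j^J\cap B_{j,S_j}$. For each $j$, the owner of the list can enumerate a set containing all of them that matter.

- Bob enumerates $\mathcal A_j^J\cap B_{j,S_j}$.
- Alice enumerates her events $e\in B_{j,S_j}$ that have $\chi_{j,e}(x)=1$ and whose slots hash into $J$.

By (2), before the restriction to $J$ these sets have weight at most $2W/\kappa$, except on an event of probability $2^{-\lambda}$. The unrestricted sets do not depend on the seed, and their members occupy distinct slots. Apply Lemma 6 to each weight class. Except with further probability $\ell2^{-\lambda}$ over the seed, the enumerated weight is at most
$$\sigma=\widetilde O\Big(\frac DG\cdot\frac W\kappa+\lambda n^{1/6}\Big)=\widetilde O(n^{11/36}).$$
Call a violation of this bound, with $\chi_S=1$, an *overflow*.

The owner assigns $\widetilde O(w_e)$ positions to each enumerated event, one for each gate of $g_e$, and stops when the weight would exceed $\sigma$. At a given position, the owner names the event and the gate. Bob says whether $(j,e)\in P$, and Alice reports $\chi_{j,e}(x)$. If both answers are positive they evaluate the gate, and otherwise they output $1$. Unused positions also output $1$. Each position thus defines a gate.

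The factors $g_e$ from $S'$ contribute $\widetilde O(dn^{1/6})$ more gates. So, unless there is an overflow, each product in (6) is an AND of $\widetilde O(\sigma)$ gates. By Lemma 5, this AND has an approximator with values in $[0,1]$, pointwise error $2^{-\lambda}$, and cost
$$\widetilde O\big(\sqrt{\sigma\lambda}\big)=\widetilde O\big(n^{(11/36+5/36)/2}\big)=\widetilde O(n^{2/9}).$$

Define $q_{\rm small}$ from (4) by dropping the discarded states and using these approximators in (6). Sum the errors of the approximators and the overflows over all $J$, all sequences, and all $S'$. The expectation of this sum over $x$ and the seed is at most $2^{\widetilde O(d)}2^{-\lambda}$, where the first factor does not depend on $\lambda$. Choose $\lambda=\widetilde O(d)$ to make this at most $\delta$. By Markov's inequality, some balanced seed has error at most $4\delta$, and Bob uses that seed. ∎

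We are now ready to prove the structural theorem.

*Proof of Theorem 3.* Fix $t$, and run the protocols of Lemma 9 and Section 4.1. Put $F=F_{\rm med}F_{\rm small}$ on complete runs, and $F=0$ on all other runs. A successful test certifies that $f_t(x)=0$. So Lemmas 9–12 give $\Pr[F\ne f_t]=O(\delta)$.

Let $q_{\rm med}$ be the approximator of Lemma 10. Put $q=q_{\rm med}\,q_{\rm small}$ on complete runs, and $q=0$ otherwise. Since $q_{\rm med}$ takes values in $[0,1]$, Lemma 13 gives $\mathbf E|q-F|=O(\delta)$. The function $q$ has cost $c=\widetilde O(n^{2/9})$.

The algorithm outputs the indicators of $X_h$ for all transcripts $h$ of length at most $c$. Their span contains $q$, whatever $t$ is. Alice's messages come from Lemma 7, from averages over populations, and from the covering procedure. All of these can be computed in time $\operatorname{poly}(|X|)2^{\widetilde O(n^{2/9})}$ without knowing $t$. ∎

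## 5 Learning algorithms

Represent an example by the set of literals that it falsifies, a subset of a universe of size $2n$. Every conjunction then has the form $f_t$. The features of Theorem 3 are defined only on the sample, so our hypothesis recomputes them with the query point included.

**The hypothesis.** Draw $m$ labeled examples and $m-1$ unlabeled examples. On input $x$, sort these $2m-1$ points together with $x$, and apply Theorem 3. Use the labeled examples to choose a function in the span of the features and a threshold, as specified below. Output the resulting prediction at $x$.

Suppose that $x$ is itself a random example, and condition on the multiset of all $2m$ examples with their labels. The features are then fixed, the labeled half is a uniformly random half, and $x$ is uniform in the other half. Thresholds of functions in an $r$-dimensional space induce at most $(2m)^{O(r)}$ labelings. By Hoeffding's inequality for sampling without replacement and a union bound,
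$$\mathbf E[\text{error of the hypothesis}]\le\mathbf E[\text{training error}]+O\Big(\sqrt{r\log m/m}\Big).\tag{7}$$
We take $m=\operatorname{poly}(r,1/\delta)$, so that the last term is at most $\delta$. If this sample is larger than Theorem 3 allows, then the claimed running times exceed $2^n$, and a lookup table suffices.

*Proof of Theorem 1.* Use labels $y\in\{-1,1\}$ and take $\delta=1/(30s)$. By linear programming, choose $Q$ in the span to minimize the average of $\max(0,1-yQ(x))$ over the labeled examples. Predict with the sign of $Q$.

The function $H=2(\sum_ja_jT_j-b)+1$ satisfies $yH(x)\ge1$ on every example. Replace each $T_j$ by its approximator from Theorem 3. This gives a function in the span whose average loss on all $2m$ points is at most $2s\delta$. That function does not depend on which half is labeled. So the expected training loss of $Q$, which bounds its training error, is at most $2s\delta$.

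By (7), the expected error of the hypothesis is at most $1/10$. With probability at least $3/5$, its error is at most $1/4$. This holds under every distribution, so boosting [Fre95] completes the proof. ∎

*Proof of Theorem 2.* Use labels $y\in\{0,1\}$ and take $\delta=\varepsilon/8$. Following [KKMS08], choose $Q$ in the span to minimize the average of $|Q(x)-y|$ over the labeled examples, and then choose the best threshold. A uniform threshold in $(0,1)$ errs at $x$ with probability at most $|Q(x)-y|$. So the training error is at most this average.

Comparing with the approximator of an optimal conjunction, the expected training error is at most $\mathrm{opt}+\delta$. By (7), the expected error is at most $\mathrm{opt}+\varepsilon/4$. With probability $\Omega(\varepsilon)$, the error is at most $\mathrm{opt}+\varepsilon/2$. Repeat $O(\varepsilon^{-1}\log(1/\beta))$ times and select the best hypothesis on a fresh sample. ∎

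## A Proof of the decomposition lemma

### A.1 Two useful lemmas

For a nonnegative unit vector $b$, define its level sets $B_g(b)=\{i:2^{-g}<b_i\le2^{1-g}\}$ for $g\in[\ell]$. Note that $|B_g(b)|\le4^g$.

**Lemma 14.** *If $y\ne\emptyset$ and $\langle b,y\rangle\ge|y|/C$ with $C\le4n$, then some $g\in[\ell]$ satisfies*
$$2^g\le4\ell C\cdot\frac{|y\cap B_g(b)|}{|y|}.$$

*Proof.* Entries that are at most $2^{-\ell}$ contribute at most $|y|/(2C)$ to the inner product. So some $g$ has $2^{1-g}|y\cap B_g(b)|\ge|y|/(2C\ell)$. ∎

**Lemma 15.** *Let $Z_0$ be a nonempty multiset of subsets of $[n]$, all of size $z\ge1$, and let $K\ge2$. In time $\operatorname{poly}(|Z_0|)n^{O(K)}$ one can find $Z\subseteq Z_0$ with $|Z|\ge n^{-O(K^2\log n)}|Z_0|$ whose mean vector $v$ satisfies*
$$\mathbf E_{y,y'\sim Z}\langle y,y'\rangle^K\le8\|v\|^{2K}.$$

*Proof.* Start with $Z=Z_0$. For a tuple $\sigma$ of elements, let $\pi(\sigma)$ be the fraction of $Z$ that contains them, and let $v_\sigma$ be the mean of those sets. Put $\tau=1/(Kn^K)$.

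Suppose that some $\sigma$ of length less than $K$ has $\pi(\sigma)\ge\tau$ and $\|v_\sigma\|^2>(1+1/K)\|v\|^2$. Then restrict $Z$ to the sets containing $\sigma$, and repeat. We always have $z^2/n\le\|v\|^2\le n$, so there are $O(K\log n)$ restrictions.

At termination, let $m_j=\mathbf E\langle y,y'\rangle^j=\sum_{\sigma\in[n]^j}\pi(\sigma)^2$. We have $\sum_\sigma\pi(\sigma)=z^j$ and $\|v_\sigma\|^2\le z$. So for $j<K$,
$$m_{j+1}=\sum_{\sigma\in[n]^j}\pi(\sigma)^2\|v_\sigma\|^2\le(1+1/K)\|v\|^2m_j+\tau z^{j+1}.$$
Jensen's inequality gives $\|v\|^2m_j\ge\|v\|^{2j+2}\ge z^{j+1}/n^K$. Hence $m_{j+1}\le(1+2/K)\|v\|^2m_j$, and $m_K\le e^2\|v\|^{2K}$. ∎

### A.2 Proof of Lemma 7

Choose an even $k=O(\log(n/\eta))$ such that, with $K=2^{14}\ell^8k$, we have $2^k\ge12Kn\ell/\eta$.

**Creating a rule.** We keep a remainder for each member of $Y$, initially the whole set. While some remainder is nonempty, let $z\geq1$ be the most common size among the nonempty remainders. Apply Lemma 15 to the remainders of size $z$, obtaining $Z$ and $v$.

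For $y\in Z$, write
$$y=\alpha(y)v+y^\perp,\qquad\alpha(y)=\langle y,v\rangle/\|v\|^2.$$
Then $0\le\alpha\le n$ and $\mathbf E\alpha=1$. So at least a $1/(Kn)$ fraction of $Z$ has $\alpha\ge1-1/K$. Since $\|v\|\ge z/2^h$, each such $y$ satisfies $\langle v/\|v\|,y\rangle\ge|y|/2^{h+1}$.

Apply Lemma 14 and take the most common level. We obtain $g\in[\ell]$, the set $V=B_g(v/\|v\|)$, and $Z^*\subseteq Z$ with $|Z^*|\ge|Z|/(Kn\ell)$. Every $y\in Z^*$ satisfies
$$\alpha(y)\ge1-1/K\qquad\text{and}\qquad2^g\le8\ell\,2^h\,\frac{|y\cap V|}{|y|}.\tag{8}$$
The new rule has $V_a=V$ and $g_a=g$. It removes the piece $y\cap V$ from each $y\in Z^*$.

**Item 1.** Each rule removes an element from a $2^{-\widetilde O(1)}$ fraction of the nonempty remainders. Their total size starts at most $n2^n$, so there are $2^{\widetilde O(1)}$ rules.

Whenever a set of size at most $n$ is exhausted by successive pieces, the ratios $|\text{piece}|/|\text{remainder}|$ sum to at most $1+\ln n\le\ell$. Summing (8) therefore proves item 1.

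**The family $\mathcal B_a$.** Define the tensors
$$T_j=\mathbf E_{y\sim Z}\big[\alpha(y)^{K-j}(y^\perp)^{\otimes j}\big].$$
We have $\langle y,y'\rangle=\alpha(y)\alpha(y')\|v\|^2+\langle y^\perp,y'^\perp\rangle$. The binomial theorem gives
$$\mathbf E\langle y,y'\rangle^K=\sum_{j=0}^K\binom Kj\|v\|^{2(K-j)}\|T_j\|^2.$$
Every term is nonnegative. Let $T$ be the restriction of $T_k$ to $V^k$. By Lemma 15,
$$\|T\|\le3(k/K)^{k/2}\|v\|^k.\tag{9}$$

For a tuple $\sigma$ over $V$ of length less than $k$, let $T(\sigma,\cdot)$ be the subtensor whose first indices are $\sigma$. When it is nonzero, define the nonnegative unit vector
$$b_\sigma(i)=\|T(\sigma,i,\cdot)\|/\|T(\sigma,\cdot)\|,\qquad i\in V.$$
Let $\mathcal B_a$ consist of the pairs $(B_{h'}(b_\sigma),h')$, for all such $\sigma$ and all $h'\in[\ell]$. This family can be computed within the stated time.

**Item 2.** Let $t\subseteq V$ be nonempty and disjoint from at least an $\eta$ fraction of $Y_a$, or equivalently of $Z^*$. Since $k$ is even, every $y\in Z$ contributes nonnegatively to
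$$\langle T,t^{\otimes k}\rangle=\mathbf E\big[\alpha(y)^{K-k}\langle y^\perp,t\rangle^k\big].$$
If $y\in Z^*$ avoids $t$, then $\langle y^\perp,t\rangle=-\alpha(y)\langle v,t\rangle$. Its contribution is then $\alpha(y)^K\langle v,t\rangle^k\ge\langle v,t\rangle^k/4$. Also, $\langle v,t\rangle\ge|t|2^{-g}\|v\|$. By (9) and the choice of $k$,
$$\frac{\langle T,t^{\otimes k}\rangle}{\|T\|}\ge\frac{\eta}{12Kn\ell}\Big(|t|2^{-g}\sqrt{K/k}\Big)^k\ge\Big(\frac{|t|}{C}\Big)^k,\qquad\text{where }C=2^{g+1}\sqrt{k/K}\le n.$$

On the other hand, every nonzero entry of $T$ satisfies
$$|T(i_1,\dots,i_k)|=\|T\|\prod_{j=1}^kb_{(i_1,\dots,i_{j-1})}(i_j).$$
Summing over $t^k$, last index first, gives $\langle T,t^{\otimes k}\rangle\le\|T\|\big(\max_\sigma\langle b_\sigma,t\rangle\big)^k$. So some $\sigma$ has $\langle b_\sigma,t\rangle\ge|t|/C$. By Lemma 14, some $(B,h')\in\mathcal B_a$ satisfies
$$2^{h'}\le4\ell C\cdot\frac{|t\cap B|}{|t|}.$$

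Remove the piece $t\cap B$ and repeat. The remainder of $t$ is still disjoint from at least an $\eta$ fraction of $Y_a$. The weights of the resulting pieces sum to at most
$$4\ell^2C=8\ell^2\sqrt{k/K}\cdot2^g=\frac{2^g}{16\ell^2},$$
as required. ∎
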